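\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\Op}{{\bf Op}}
\newcommand{\eb}{{\bf e}}
\newcommand{\gf}{\mathfrak g}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Err}{\mathcal E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Factorization of real $\PGL_n$-opers}
\author{Claude}
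\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the real $\PGL_n$-opers on a compact Riemann surface correspond bijectively to real opers with real exponents on any nodal degeneration, together with a lattice of twist parameters at each node. This extends Dehn--Thurston coordinates to every rank, and reduces the classification of real opers in all genera to the thrice-punctured sphere.
\end{abstract}

\maketitle

\section{Statement of the result}

Let $X$ be a compact Riemann surface of genus $g\ge2$, and let $n\ge 2$. The $\PGL_n$-opers on $X$ form an affine space $\Op(X)$ of dimension $(n^2-1)(g-1)$ \cite{BD}. We call an oper \emph{real} if its projective holonomy is conjugate to its complex conjugate, and we write $\Op^\RR(X)$ for the set of these. In the analytic Langlands correspondence, real opers describe the spectrum of the quantum Hitchin system \cite{Te,EFK}, so one would like to list them.

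For $n=2$ this is classical. Real opers are isolated \cite{Fa}, they arise by grafting along multicurves \cite{Go}, and each multicurve gives exactly one on $X$ \cite{Ta,SW}; see \cite[\S4]{GT} for a review. They are therefore listed by Dehn--Thurston coordinates. For $n\ge3$, discreteness was proved only recently by Dimakis and Wentworth \cite{DW}\footnote{They also report a proof by Etingof, Frenkel and Kazhdan, in a preprint that we have not seen.}. The purpose of this paper is to determine, for all $n$, how $\Op^\RR(X)$ is assembled from the pieces of $X$.

Let $X_\infty$ be a stable curve obtained by pinching a system of disjoint simple closed curves on $X$. Let $X_L$ be the surface in which each node is replaced by a cylinder of length $L$, with coordinate $w=x+iy$, $y\in\RR/2\pi\ZZ$. Averaging the coefficients of an oper around such a neck gives a polynomial in $\partial_w$. Its roots are the \emph{exponents} of the oper.

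A real oper on $X_\infty$ has regular singularities at the nodes, with matching exponents, and a real structure of logarithmic growth (Definition \ref{def:real}). Suppose that its exponents $\mu_1,\dots,\mu_n$ at a node are real. We will see in \S\ref{sec:neck} that then $2(\mu_j-\mu_l)\in\ZZ$, and that the real structures on the two sides of the node differ, on the solution $e^{\mu_jw}$, by a phase $u(\mu_j)$. A \emph{charge} at this node is a set of $n$ \emph{distinct} points $(m_j,e_j)\in\RR^2$ such that
\begin{equation}\label{eq:charge}
m_j=2\mu_j\ ,\qquad \sum e_j=0\ ,\qquad \frac{\exp(2\pi i e_j)}{u(\mu_j)}\ \text{ is independent of } j\ .
\end{equation}

\begin{theorem}\label{thm:main}
Every real oper on $X$ extends uniquely to a continuous family of real opers over Teichm\"uller space. As $L\to\infty$, its value on $X_L$ converges to a real oper $D$ on $X_\infty$ with real exponents, and its exponents in each neck are
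\begin{equation}\label{eq:asymptotics}
\frac{m_j}{2}+\frac{\pi i\,e_j}{L}+o(1/L)\ ,
\end{equation}
where $\{(m_j,e_j)\}$ is a charge for $D$. The resulting map
$$
\Op^\RR(X)\longrightarrow\left\{\begin{array}{c}\text{real opers on $X_\infty$ with real exponents,}\\ \text{together with a charge at each node}\end{array}\right\}
$$
is a bijection. The Dehn twist about a pinched curve, taken in the appropriate direction, acts by $(m_j,e_j)\mapsto(m_j,e_j+m_j)$ at that node and fixes the remaining data.
\end{theorem}

Let $\Lambda$ be the weight lattice of $\SL_n$, and let $\rho=(\frac{n-1}2,\dots,\frac{1-n}2)$. For $m^1,m^2,m^3\in\Lambda/S_n$, let $\mathcal P(m^1,m^2,m^3)$ be the set of real opers on $\PP^1\setminus\{0,1,\infty\}$ with exponents $m^1/2$, $m^2/2$, $m^3/2$. This set depends neither on $X$ nor on $g$.

\begin{corollary}\label{cor:pants}
A pants decomposition of $X$, with a choice of origins for the twist parameters, determines a bijection
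$$
\Op^\RR(X)\ \simeq\coprod_{(m,e)\in((\Lambda\times\Lambda)/S_n)^{3g-3}}\ \ \prod_{\text{\rm pants }P}\mathcal P(m|_{\partial P})\ ,
$$
where a curve $\gamma$ contributes $m_\gamma$ on one side and $-m_\gamma$ on the other.
\end{corollary}

\begin{corollary}\label{cor:graft}
Each labelling of the pinched curves by dominant weights determines a real oper on $X$, and distinct labellings give distinct opers. Unless every label is a multiple of $\rho$, this oper is not the symmetric power of a real $\PGL_2$-oper.
\end{corollary}

Corollary \ref{cor:graft} is a higher rank counterpart of grafting. The set $(\Lambda\times\Lambda)/S_n$ is that of Wilson--'t~Hooft charges \cite{Ka}. For $n=2$ these were matched with Dehn--Thurston coordinates in \cite{DMO}, and line operators were related to real opers in \cite{GT}. Labelling a spectrum by degenerating the curve is also the method of \cite{HKRW} for Gaudin models.

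The set $\mathcal P(m^1,m^2,m^3)$ lies in an affine space of dimension $(n-1)(n-2)/2$. For $n=2$ it has at most one element, and the charges are complete invariants. For $n\ge3$ we do not enumerate it.

\section{Preliminaries}

Throughout, $C$ and $c$ are positive constants that may change from line to line.

\subsection{Opers and plumbing}\label{sec:plumbing}

An oper is a differential operator $D:K^{(1-n)/2}\to K^{(1+n)/2}$ with local expression
$$
D=\partial^n+Q_2\partial^{n-2}+\dots+Q_n\ .
$$
Nothing below depends on the choice of a square root of $K$. The jets $v=(f,f',\dots,f^{(n-1)})^t$ of solutions are the flat sections of the connection $\nabla=d-A\,dz$ on the jet bundle $V$, where $A$ is the companion matrix of $D$. The transition matrices of $V$ are lower triangular and independent of $D$, and their $j$-th diagonal entries define $K^{j-(n+1)/2}$. Adding $a=\sum q_j\partial^{j-1}$ to $D$ changes $A$ by $\dot A=-\eb_nq^t$, and $\dot A\,dz$ is a global holomorphic form.

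Let $X^\circ$ be the complement of the nodes in $X_\infty$. Fix a projective structure on the normalization, and projective coordinates $z_\pm$ on disjoint discs $|z_\pm|<2$ about the two preimages of each node. The \emph{ends} of $X^\circ$ are the sets $0<|z_\pm|<1$, and their complement is the \emph{core}. On the ends we use the coordinates $w=\mp\log z_\pm$. The surface $X_L$ is defined by $z_+z_-=e^{-L}$, and on its necks $w=-\log z_+=L+\log z_-$. We fix a conformal metric on $X^\circ$ equal to $|dw|^2$ on the ends. It induces one on $X_L$, and $\delta$ denotes the distance to the core.

An oper on $X_\infty$ is an oper on $X^\circ$ whose coefficients in the coordinate $w$ are holomorphic at $z_\pm=0$, with the same values on the two sides of each node. For every $L\le\infty$, the projective structure gives an affine identification of $\Op(X_L)$ with $\bigoplus_{k=2}^nH^0(X_L,\omega^k)$, where $\omega$ is the dualizing sheaf \cite{DIZ}. These spaces are fibers of a holomorphic vector bundle over a disc in the variable $e^{-L}$. A graded trivialization identifies them all with one vector space $B$.

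For $b=(b_k)\in B$, set $R\cdot b=(R^kb_k)$ and $|b|=\max\|b_k\|^{1/k}$. If $R\ge 1$ and $|b|\le R$, then $Q_k=b_k+O(R^{k-1})$, and on a neck $Q_k$ differs from its average by $O(R^ke^{-\delta})$. For bounded $b$, the opers on $X_L$ and on $X_\infty$ differ by $O(e^{-L/2})$ on the core and on each half of a neck. The same estimates hold for derivatives.

We also allow $X_L$, $0\le L\le\infty$, to be a continuous path in Teichm\"uller space. In that case there are no necks, and $\delta=0$.

\subsection{Real structures}

\begin{definition}\label{def:real}
A \emph{real structure} for an oper is a flat antilinear map $\sigma v=G\bar v$ of $V$ with $\det G=1$, defined up to $n$-th roots of unity. On $X^\circ$ we require it to be \emph{tempered}, meaning that $|G|\le C(1+\delta)^C$. An oper is \emph{real} if it has a real structure.
\end{definition}

On a compact surface this agrees with the earlier definition. Analytic continuation changes $\sigma$ by a character, which we call its \emph{multiplier}\footnote{Twisting $V$ by a flat line bundle of order $n$ changes the multiplier by its square. Thus for $n$ odd, $\Op^\RR(X)$ is in bijection with the set of real $\SL_n$-opers of \cite{DW}. For $n$ even, a real oper has $2^{2g}$ such lifts if its multiplier is a square, and none otherwise.}. Flatness means that
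\begin{equation}\label{eq:flat}
\partial G=AG\ ,\qquad \dbar G=-G\bar A\ .
\end{equation}
Set $\tau=G_{1n}$. By \eqref{eq:flat}, the last column of $G$ is the jet of $\tau$, the other columns are obtained from it by applying differential operators in $\dbar$, and $D\tau=\overline{D^t}\tau=0$. In particular, if $a=\sum q_j\partial^{j-1}$ is holomorphic and $a\tau=q^tG\eb_n$ vanishes on an open set, then $q^tG=0$ there. Hence
\begin{equation}\label{eq:nonzero}
a\tau=0\quad\Longrightarrow\quad a=0\ .
\end{equation}

\begin{lemma}\label{lem:scalar}
A flat tempered endomorphism $\xi$ of $V$, possibly with a unitary multiplier, is a locally constant scalar. Consequently, a real structure is unique up to roots of unity, and $\sigma^2=\pm1$.
\end{lemma}

\begin{proof}
Suppose that $\xi$ is not lower triangular. A nonzero entry $\xi_{j,j+k}$ with $k$ maximal is a holomorphic section of $K^{-k}$ twisted by a flat unitary bundle. In the frame $dw^{-k}$ its order at each puncture is nonnegative. This is impossible, because every component has negative Euler characteristic. So $\xi$ multiplies all solutions by the function $\xi_{11}$. Taking Wronskians shows that $\xi_{11}^n$ is constant.
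\end{proof}

Part (ii) of the next lemma is the positivity found in \cite{DW}, and part (i) is an integrated form of their computation.

\begin{lemma}\label{lem:orth}
Let $D$ be a real oper, and let $a$ be a variation of $D$ which, if there are punctures, does not change the exponents.
\begin{enumerate}
\item[(i)] If $D'=D+a$ is real with the same multiplier, then $\int a\tau\,\overline{a\tau'}=0$.
\item[(ii)] If the linearization of \eqref{eq:flat} in the direction $a$ has a tempered solution $\dot G$ with the same multiplier as $G$, then $a=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\tr(\dot AG\overline{G'})\,dz$ is single valued, and it decays exponentially on the ends. By \eqref{eq:flat},
$$
\dbar\tr(\dot AG\overline{G'})=\tr(\dot AG\overline{\dot A}\,\overline{G'})=(q^tG\eb_n)\overline{(q^tG'\eb_n)}=a\tau\,\overline{a\tau'}\ .
$$
Stokes' theorem gives (i). With $\dot G$ in place of $G'$ on the left, we get $\int|a\tau|^2=0$, and \eqref{eq:nonzero} applies.
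\end{proof}

\subsection{An a priori bound}

The following is a Schwarz lemma for the Toda system; compare the maximum principle in \cite{DL}.

\begin{proposition}\label{prop:bound}
Let $R\ge1$, and let $b$ be a real oper on the compact surface $X_L$ with $|b|\le R$. Then $|G|+|G^{-1}|\le C(R+\delta)^C$, where $C$ is independent of $b$, $R$ and $L$.
\end{proposition}

\begin{proof}
Let $W_k=\det(\partial^j\dbar^l\tau)_{0\le j,l<k}$. Up to sign this is the upper right $k\times k$ minor of $G$, so $|W_0|=|W_n|=1$. Jacobi's determinant identity gives
$$
\partial\dbar\log W_k=W_{k-1}W_{k+1}/W_k^2
$$
where $W_k\ne0$. Let $\eta|dz|^2$ be the hyperbolic metric, normalized by $\partial\dbar\log\eta=2\eta$. Choose $c_k>0$ with $c_0=c_n=1$ and $c_{k-1}c_{k+1}/c_k^2=k(n-k)$. The functions $f_k=\log(|W_k|\eta^{k(n-k)/2}/c_k)$ are globally defined, and
$$
\partial\dbar f_k\ge k(n-k)\,\eta\,\bigl(1-e^{f_{k-1}+f_{k+1}-2f_k}\bigr)\ .
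$$
Evaluating at a maximum of $f_k$ gives $2\max f_k\le\max f_{k-1}+\max f_{k+1}$. As $\tau\not\equiv0$, all these maxima are finite, by induction. They form a convex sequence vanishing at $k=0$ and $k=n$. Hence $f_1\le0$.

The hyperbolic metrics of a plumbing family satisfy $c(1+\delta)^{-2}\le\eta\le C$ \cite{Wo}. Therefore $|\tau|\le C(1+\delta)^{n-1}$. Now rescale a disc of radius $1/R$ to unit size. The operators $D$ and $D^t$ then range over a compact family. On the space of common solutions of $D$ and $\overline{D^t}$, which has dimension $n^2$, the supremum norm thus controls derivatives at the center uniformly. This bounds $G$, and $\det G=1$ bounds its inverse.
\end{proof}

It follows that a limit of real opers is real, also when $L\to\infty$. By Lemma \ref{lem:scalar}, suitable determinations of the real structures converge as well. In particular, $\sigma$ can be chosen continuously along a path of real opers.

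\subsection{Long cylinders}\label{sec:neck}

Fix an oper $D$ on $X_\infty$ and a node, and let $\nu_\alpha$ be the distinct exponents there. For an oper near $D$, let $A_0$ be the average of $A$ around the neck or end. Let $E_\alpha$ be the spectral subspace of $A_0$ for the eigenvalues near $\nu_\alpha$. Write
$$
A_0=M+iS\ ,\qquad M|_{E_\alpha}=\re\nu_\alpha\ .
$$
Since $A_0$ is a companion matrix, $S$ has a cyclic vector in each $E_\alpha$.

\begin{lemma}\label{lem:neck}
Suppose that $D$ is real.
\begin{enumerate}
\item[(i)] We have $\sigma^2=1$, and $e^{4\pi iM}$ is the multiplier around the node. On the two ends there are unique antilinear involutions $\sigma_\pm$, commuting with $M$ and $S$, such that
\begin{equation}\label{eq:end}
\sigma=e^{2iyM+2ixS}\sigma_\pm+O(e^{-c\delta})\ .
\end{equation}
\item[(ii)] Consider a sequence of real opers on $X_L$, $L\to\infty$, converging to $D$. After passing to a subsequence, their real structures satisfy
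\begin{equation}\label{eq:neck}
\sigma=e^{2iyM+2ixS}h_++O(e^{-c\delta})
\end{equation}
on the whole neck, where $h_+$ is constant, preserves each $E_\alpha$, and tends to $\sigma_+$. Moreover, for some $n$-th root of unity $\chi$,
\begin{equation}\label{eq:quantization}
e^{2iLS}\longrightarrow\chi\,\sigma_-\sigma_+^{-1}\ .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the two cases together, writing $\Err$ for any term of size $O(e^{-c\delta})$. Both $\sigma$ and $\sigma^{-1}$ are polynomially bounded in $\delta$, so
$$
\partial_x\sigma=A_0\sigma-\sigma A_0+\Err\ ,\qquad\partial_y\sigma=i(A_0\sigma+\sigma A_0)+\Err\ .
$$
Also $\sigma(w+2\pi i)=\kappa\sigma(w)$ with $\kappa^n=1$. On the block $\sigma_{\alpha\beta}$, left and right composition with $A_0$ have spectra near $\nu_\alpha$ and $\bar\nu_\beta$, respectively.

If $\re\nu_\alpha\ne\re\nu_\beta$, integrate the first equation over a distance $\delta/2$ in the direction in which solutions decay. This gives $\sigma_{\alpha\beta}=\Err$. If $\exp2\pi i(\nu_\alpha+\bar\nu_\beta)\ne\kappa$, integrating the second equation around the circle gives the same conclusion. One of these cases occurs whenever $\alpha\ne\beta$. No diagonal block can then be $\Err$, so $e^{4\pi iM}=\kappa$.

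Let $h$ be the block diagonal part of $e^{-2iyM}\sigma$. It is periodic in $y$, and $\partial_yh=-[S,h]+\Err$. On diagonal blocks $\ad S$ has spectrum near zero, so periodicity forces $[S,h]=\Err$. Hence
\begin{equation}\label{eq:h}
\partial_yh=\Err\ ,\qquad\partial_xh=2iSh+\Err\ .
\end{equation}

In case (i), $S$ has real spectrum, so $e^{2ixS}$ grows polynomially. Then $\sigma_\pm=\lim e^{-2ixS}h$ exists, commutes with $M$ and $S$, and satisfies \eqref{eq:end}. It follows that $\sigma_\pm^2=\sigma^2=\pm1$. Since $\sigma_\pm$ preserves each eigenline of $A_0$, the sign is positive.

In case (ii), let $\varphi$ be a unit left eigenvector of $S$, with eigenvalue $s$. By \eqref{eq:h}, $\partial_x\log|\varphi h|=-2\im s+\Err$ wherever $\delta$ exceeds a fixed constant. Integration across the neck gives $|\im s|\le C/L$. Therefore $|e^{2ixS}|\le C(1+|x|)^n$ for $|x|\le L$. Put $h_\pm=e^{\mp iLS}h(L/2)$. Integrating \eqref{eq:h} from the middle of the neck yields
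$$
h=e^{2ixS}h_++\Err=e^{2i(x-L)S}h_-+\Err\ .
$$
So $h_\pm$ are bounded. Comparison with \eqref{eq:end} shows that their limits are $\sigma_\pm$, up to roots of unity. Finally, $h_-h_+^{-1}=e^{2iLS}$.
\end{proof}

We define $u(\mu)$ to be the eigenvalue of $\sigma_-\sigma_+^{-1}$ on the $\mu$-eigenline of $A_0$. These numbers have modulus one, and they are well defined up to a common root of unity. This completes the definition \eqref{eq:charge}.

\section{Proof of the main theorem}

\subsection{Paths of real opers}

Let $b:[L_0,\infty)\to B$ be a continuous path such that $b(L)$ is a real oper on $X_L$. We examine it at two scales. Take either a sequence $R_\ell\to\infty$ or the constant sequence $R_\ell=1$, and set $\beta_\ell=R_\ell^{-1}\cdot b$. We pass to subsequences freely. A \emph{limit arc} is a Hausdorff limit of uniformly bounded sets $\beta_\ell(I_\ell)$, where $I_\ell=[L_\ell,L'_\ell]$ and $L_\ell\to\infty$. It is compact and connected.

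When $R_\ell\to\infty$, we regard $\beta\in B$ as the spectral curve $\lambda^n+\sum\beta_k\lambda^{n-k}=0$ over $X_\infty$, and we call the $n$ values of $\lambda/dw$ at a node its \emph{residues}. When $R_\ell=1$, the residues of $\beta$ will mean its exponents. In both cases, $s(\beta)$ is the vector of imaginary parts of all residues, arranged in decreasing order at each node.

Suppose that $R_\ell\to\infty$, and fix $\beta_0\in B$. Let $Y$ be obtained from $X^\circ$ by cutting off the ends at $\delta=x_0$, for $x_0$ large, and deleting small discs about the finitely many points where the number of distinct roots drops. The distinct roots of $\beta_0$ form an unramified cover $\widetilde Y\to Y$. For $\beta$ near $\beta_0$, the roots of $\beta$ cluster around those of $\beta_0$. The sum over each cluster is a holomorphic $1$-form $\lambda^\beta$ on $\widetilde Y$.

\begin{lemma}\label{lem:periods}
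Every point $\beta_0$ of a limit arc has a compact neighborhood $U$ with the following property. Suppose that $\beta_\ell(I_\ell)\subset U$, $\beta_\ell(L_\ell)\to\beta$ and $\beta_\ell(L_\ell')\to\beta'$. Then:
\begin{enumerate}
\item[(i)] $\langle s(\beta_0),\,L'_\ell\, s(\beta')-L_\ell\, s(\beta)\rangle=o(L_\ell')$;
\item[(ii)] if $R_\ell\to\infty$, the form $\im(\lambda^{\beta'}-\lambda^\beta)$ is exact on $\widetilde Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $R_\ell=1$, and let $\nu_j(L)$ be the exponents in a neck. By \eqref{eq:quantization}, when $L\to\infty$ and $b(L)\to\beta_0$, the numbers $\exp(2iL\im\nu_j)$ accumulate on a fixed finite set. So for $U$ small and $L$ large they avoid some point of the circle. Thus $L\im\nu_j$ varies by at most $\pi$ on $I_\ell$, which gives (i).

Now let $R=R_\ell\to\infty$. Cover $Y$ by finitely many small coordinate discs, and use the part $\delta\ge x_0/2$ of each neck as a further chart. Divide the $j$-th component of $v$ by $R^{j-1}$. Then $A=R\hat A$, where $\hat A$ is the companion matrix of $\beta_\ell$ up to $O(1/R)$. For $x_0$ large and $U$ small, $\hat A$ stays close to a constant matrix on a slight enlargement of each disc, and on the part $\delta\ge x_0/4$ of each neck. The distinct eigenvalues of this constant matrix index the clusters in the chart.

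Call a quantity \emph{negligible} if it is $O(R^{-N}e^{-c\delta})$, where $N$ may be taken as large as we wish. We use the standard block diagonalization \cite{Wa}. First change frame by a holomorphic function of $\hat A$ that splits it into blocks. Then remove the off-diagonal terms, one power of $1/R$ at a time, by solving Sylvester equations. Each remainder contains a derivative of $\hat A$, and these are $O(e^{-\delta})$. After finitely many steps the off-diagonal part of the connection is negligible. The trace of a diagonal block $A_\alpha$ is $R$ times the sum of the roots in that cluster, up to $O(1)$.

In this frame the off-diagonal blocks of $\sigma$ are also negligible. Indeed, take two clusters, near $\lambda_1\ne\lambda_2$, and a direction $\zeta$ with $\re\zeta(\lambda_1-\lambda_2)<0$. In that direction the corresponding block solves a linear equation which contracts at a rate at least $cR$. By Proposition \ref{prop:bound}, the block is polynomially bounded and the inhomogeneous term is negligible. Integrate along a segment of fixed length in a disc, or of length $\delta/2$ in a neck. The same argument shows that the transition matrices between our frames respect the clusters, up to negligible terms.

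Consequently, each diagonal block $G_\alpha$ has a polynomially bounded inverse. By \eqref{eq:flat}, the phase $\theta_\alpha=\arg\det G_\alpha$ satisfies
\begin{equation}\label{eq:phase}
d\theta_\alpha=2\im(\tr A_\alpha\,dz)+O(1)\ .
\end{equation}
Let $\Theta_\alpha(z)$ be the total increment of $\theta_\alpha(z)$ as $L$ runs through $I_\ell$. For $U$ small, the block determinants of the transition matrices stay near fixed nonzero values. So the $\Theta_\alpha$ agree up to $O(1)$ on overlaps, and they add up to $O(1)$ where clusters merge into a cluster of a neck. Integrating \eqref{eq:phase} around a loop in $\widetilde Y$, at both endpoints of $I_\ell$, and dividing by $R$, we obtain (ii).

It also follows that on each component $\Sigma$ of $\widetilde Y$ the increment equals a constant $\Theta_\Sigma$, up to $O(R)$. For a cluster $\alpha$ in a neck, let $r_\alpha$ be the residue of $\beta_0$, and let $s_\alpha(\beta)$ be the sum of the imaginary parts of the nearby residues of $\beta$. By \eqref{eq:phase}, the increments of $\theta_\alpha$ at $w=L-x_0$ and at $w=x_0$ differ by
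$$
2R\bigl(L_\ell's_\alpha(\beta')-L_\ell s_\alpha(\beta)\bigr)+o(RL_\ell')\ .
$$
This difference is also a signed sum of constants $\Theta_\Sigma$, up to $O(R)$. Multiply by $\im r_\alpha$ and sum over all clusters and necks. The coefficient of $\Theta_\Sigma$ is the imaginary part of the signed sum of the residues on the sheets of $\Sigma$. It vanishes by the residue theorem. What remains is (i).
\end{proof}

\begin{lemma}\label{lem:rigid}
A limit arc $\mathcal K$ on which $s$ is constant is a point.
\end{lemma}

\begin{proof}
Suppose that $R_\ell=1$. Then $\mathcal K$ consists of real opers on $X_\infty$ satisfying the bound of Proposition \ref{prop:bound}. The real parts of their exponents lie in $\frac1{2n}\ZZ$, by Lemma \ref{lem:neck}. So the exponents are constant on $\mathcal K$. If $\mathcal K$ is not a point, it contains opers $D+a_j\to D$ with $a_j\ne0$. The real structures converge, and so the multipliers are eventually equal. Let $a$ be a limit of $a_j/\|a_j\|$. Lemma \ref{lem:orth}(i) and dominated convergence give $\int|a\tau|^2=0$, contradicting \eqref{eq:nonzero}.

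Suppose that $R_\ell\to\infty$ and that $\mathcal K$ is not a point. Let $Z$ be an irreducible component of the Zariski closure of $\mathcal K$. Normalize the reduced family of spectral curves over $Z$. By generic smoothness, over a dense Zariski open subset this is a smooth family of compact curves, in which the multiplicities of the components and the ramification over the nodes are constant. We may assume that this subset is smooth and misses the other components of the closure. It contains a point $\beta_0\in\mathcal K$.

On $Z$ near $\beta_0$, let $\Pi(\beta)$ list the imaginary parts of the periods of $\lambda^\beta$ on $\widetilde Y$ and of the individual residues. We claim that $\Pi$ is an immersion at $\beta_0$. In a local parameter $t$ on the normalized curves, write $z=z(t,\beta)$ and $\lambda=p(t,\beta)\,dz$. The variation of $\lambda$ at fixed $z$ is
$$
\dot\lambda=(\dot p\,z_t-p_t\,\dot z)\,dt\ ,
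$$
which is holomorphic. Over a node we may take $z_\pm$ to be a fixed power of $t$, so $\dot\lambda$ has at most a simple pole there. Suppose that $\dot\Pi=0$. Then the residues of $\dot\lambda$ are real. Its periods are real too, since the complement of $\widetilde Y$ is a union of discs. Hence the residues vanish, and $\dot\lambda$ is a holomorphic form with real periods. So $\dot\lambda=0$ and $\dot\beta=0$, as claimed.

Take a small closed ball about $\beta_0$ which does not contain $\mathcal K$. Follow $\beta_\ell$ within $I_\ell$, from a point tending to $\beta_0$ until it reaches the boundary of the ball. In the limit we get a connected subset of $\mathcal K\cap Z$ joining $\beta_0$ to a point $\beta'\ne\beta_0$. By Lemma \ref{lem:periods}(ii) and the hypothesis on $s$, we have $\Pi(\beta')=\Pi(\beta_0)$. This contradicts the claim.
\end{proof}

\subsection{Convergence}

\begin{proposition}\label{prop:converge}
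The path $b(L)$ converges to a real oper $D$ on $X_\infty$ with real exponents, and \eqref{eq:asymptotics} holds at each node for a charge of $D$.
\end{proposition}

\begin{proof}
If $b$ is bounded, set $R_\ell=1$ and $T_\ell=\infty$. Otherwise choose $T_\ell\to\infty$ so that $R_\ell=|b(T_\ell)|=\max_{L\le T_\ell}|b(L)|$ tends to infinity. We only consider $\beta_\ell(L)$ for $L\le T_\ell$, where it is uniformly bounded.

We first show that a limit arc $\mathcal K$ with $L_\ell'/L_\ell\to1$ is a point. If not, let $\beta_0$ maximize $|s|$ on $\mathcal K$. Passing to subintervals gives a limit arc $\mathcal K'\subset\mathcal K$ through $\beta_0$ which is not a point, and whose approximating paths lie in the neighborhood $U$ of $\beta_0$. For $\beta\in\mathcal K'$, Lemma \ref{lem:periods}(i) gives $\langle s(\beta_0),s(\beta)\rangle=|s(\beta_0)|^2$. By maximality $s(\beta)=s(\beta_0)$, contradicting Lemma \ref{lem:rigid}.

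Next, let $L_\ell\to\infty$ and $\beta_\ell(L_\ell)\to\beta$. By the previous paragraph, the maps $t\mapsto\beta_\ell(tL_\ell)$ are asymptotically equicontinuous on compact subsets of $(0,1]$. A subsequence converges locally uniformly to a bounded continuous path $\gamma$. For $t$ near $t_0$, Lemma \ref{lem:periods}(i) gives
$$
t\,\langle s(\gamma(t_0)),s(\gamma(t))\rangle=t_0\,|s(\gamma(t_0))|^2\ .
$$
So the continuous function $t|s(\gamma(t))|$ has a local minimum at every point, and is therefore constant. Letting $t\to0$ shows that $s(\beta)=0$.

By Lemma \ref{lem:rigid}, every limit arc is now a point. If $b$ were unbounded, we could take $L'_\ell=T_\ell$ and let $L_\ell\to\infty$ so slowly that $\beta_\ell(L_\ell)\to0$. The limit arc would contain both $0$ and a point of norm one. Hence $b$ is bounded, and it converges to a real oper $D$ with $s(D)=0$.

By continuity, \eqref{eq:quantization} holds as $L\to\infty$ with a single $\chi$. Label the eigenvalues $s_j$ of $S$ continuously in $L$. Then $e^{2iLs_j}\to\chi u(\mu_j)$, so $Ls_j/\pi$ tends to a real number $e_j$, and \eqref{eq:charge} and \eqref{eq:asymptotics} hold.

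It remains to see that the points $(m_j,e_j)$ are distinct. On $E_\alpha$, the limit of $S$ has a cyclic vector and $e^{2iLS}$ is bounded. So $e^{2iLS}=f_L(S)$ for polynomials $f_L$ of bounded degree with bounded coefficients. The divided difference of $e^{2iLs}$ at two eigenvalues $s_j,s_l$ of $S|_{E_\alpha}$ equals that of $f_L$, and is thus bounded. If $e_j=e_l$, its modulus would be asymptotic to $2L$.
\end{proof}

\begin{corollary}\label{cor:cover}
The real opers form a trivial covering space of Teichm\"uller space.
\end{corollary}

\begin{proof}
The holonomy of an oper is irreducible, and its centralizer in $\PGL_n(\CC)$ is trivial by Lemma \ref{lem:scalar}. It is therefore a smooth point of the character variety. There the real locus and $\Op(X)$ both have half the dimension, and Lemma \ref{lem:orth}(ii) shows that they meet transversally, as in \cite{DW}. So the projection to Teichm\"uller space is a local homeomorphism. Proposition \ref{prop:converge}, in the case without nodes, shows that paths lift. Finally, Teichm\"uller space is simply connected.
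\end{proof}

\subsection{Uniqueness}

From now on, fix a real oper $D$ on $X_\infty$ with real exponents, and a charge at each node. At a given node, let $\mu_\alpha$ be the distinct exponents and $k_\alpha$ their multiplicities. We say that opers on $X_L$, $L\to\infty$, are \emph{asymptotic to the data} if they converge to $D$ and satisfy \eqref{eq:asymptotics}.

\begin{proposition}\label{prop:unique}
Two sequences of real opers on the same surfaces $X_L$ which are asymptotic to the data are eventually equal.
\end{proposition}

\begin{proof}
Let $a$ be their difference. We may pass to a subsequence, and we choose the real structures so that both converge on the core to that of $D$. Continuation across a neck changes these determinations by the root of unity in \eqref{eq:quantization}, which is fixed by the charge. So the multipliers agree, and Lemma \ref{lem:orth}(i) gives
\begin{equation}\label{eq:orth}
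\|a\tau\|_{L^2}\le\|a\tau-a\tau'\|_{L^2}\ .
\end{equation}

On a neck, let $a_0(\partial_w)$ be the average of $a$. Let $v_\alpha$ be the $E_\alpha$-component of $h_+\eb_n$. Since $\eb_{j+1}^t=\eb_1^tA_0^j$, \eqref{eq:neck} gives
$$
a\tau=\sum_\alpha e^{2i\mu_\alpha y}F_\alpha(x)+O(\|a\|e^{-c\delta})\ ,\qquad F_\alpha=\eb_1^t\,a_0(A_0)e^{2ixS}v_\alpha\ .
$$
Fix $\alpha$, put $k=k_\alpha$, and let $s_1,\dots,s_k$ be the eigenvalues of $S|_{E_\alpha}$. Write $\eb_1^t(s-S)^{-1}v_\alpha=\varphi(s)/\prod(s-s_j)$, so that
$$
F_\alpha(x)=\frac1{2\pi i}\oint\frac{a_0(\mu_\alpha+is)\,\varphi(s)\,e^{2ixs}}{\prod(s-s_j)}\,ds\ .
$$
The polynomials $\varphi$ converge, to the same limit $\varphi_\infty$ for both sequences. In the limit $v_\alpha$ is cyclic, because $\eb_n$ is cyclic for $A_0$ and $\sigma_+$ commutes with $M$ and $S$. Also, $\eb_1^t$ is nonzero on every eigenline. Hence $\varphi_\infty(0)=\lim\eb_1^tS^{k-1}v_\alpha\ne0$.

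Substitute $s=\pi\zeta/L$, with $\zeta$ on a fixed large circle. By Taylor's formula,
$$
(L/\pi)^{k-1}a_0(\mu_\alpha+\pi i\zeta/L)=f_\alpha(\zeta)+O(\|a\|/L)
$$
for a polynomial $f_\alpha$ of degree less than $k$. Therefore, uniformly in $0\le x\le L$,
$$
F_\alpha(x)=\varphi_\infty(0)\sum_j\frac{f_\alpha(e_j)\,e^{2\pi ie_jx/L}}{\prod_{l\ne j}(e_j-e_l)}+o(\|f_\alpha\|)+O(\|a\|/L)\ .
$$
The main term is the same for $\tau$ and $\tau'$. Its $L^2$ norm is comparable to $\sqrt L\|f_\alpha\|$, as the $e_j$ are distinct. Terms with different $\alpha$ are orthogonal in the variable $y$.

Let $\mathcal N=\|a\|+\sqrt L\sum\|f_\alpha\|$, where the sum runs over all necks and all $\alpha$. The core gives $\|a\tau\|_{L^2}\ge c\|a\|$, by \eqref{eq:nonzero}. Together with the expansion above, this yields $\|a\tau\|_{L^2}\ge c\,\mathcal N$. On the other hand, for any fixed $\delta_0$, the norm of $a\tau-a\tau'$ is $o(\|a\|)$ on $\{\delta\le\delta_0\}$, and at most $o(\mathcal N)+Ce^{-c\delta_0}\|a\|$ on $\{\delta\ge\delta_0\}$. So it is $o(\mathcal N)$, and \eqref{eq:orth} forces $\mathcal N=0$ for $L$ large.
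\end{proof}

\subsection{Varying the exponents}

Let $p$ denote a choice, at each node, of real monic polynomials $p_\alpha(s)$ near $s^{k_\alpha}$ whose roots have total sum zero.

\begin{lemma}\label{lem:family}
There is a smooth family of opers $D_p$ on $X_\infty$ through $D$ for which $p_\alpha$ is the characteristic polynomial of $S|_{E_\alpha}$. It carries a smooth family of flat antilinear involutions of determinant one, deforming $\sigma$ with the same multiplier. These satisfy \eqref{eq:end} uniformly, with involutions $\sigma_\pm(p)$ that are smooth in $p$ and commute with $M$ and $S$.
\end{lemma}

\begin{proof}
It suffices to work on one component of $X^\circ$, of genus $h$ with $r$ punctures, and to prescribe $p$ independently at each puncture. Put $d=n^2-1$. By Riemann--Roch, the space $\mathcal O$ of opers with regular singularities at the punctures has real dimension $d(2h-2+r)+r(n-1)$.

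On an end, say $z=e^{-w}$, an oper near $D$ has a fundamental matrix
\begin{equation}\label{eq:levelt}
\Phi=\Psi(z)\,e^{wM}e^{w(iS+N)}\ ,\qquad\Psi(0)=1\ ,
\end{equation}
depending holomorphically on the oper. Here $N$ has a block from $E_\beta$ to $E_\alpha$ only when $\mu_\beta-\mu_\alpha$ is a positive integer. This is the usual Frobenius recursion for $\Psi$, in which the terms resonant for $D$ are kept in $N$.

The subspaces $\bigoplus_{\mu_\alpha\le\mu}E_\alpha$ define a monodromy invariant filtration of the flat sections, by order of growth. For the oper $D$, a flat linear or antilinear map is tempered exactly when it preserves this filtration. For a nearby oper, suppose that a flat antilinear map preserves the filtration, with graded part $\sigma_+$ in the frame $\Phi$. Then it equals $e^{wA_0}\sigma_+e^{-wA_0}+O(e^{-c\delta})$. If its multiplier is $e^{4\pi iM}$, then $\sigma_+$ commutes with $e^{-2\pi S}$, and hence with $S$, whose spectrum is small. In this case \eqref{eq:end} holds, and the characteristic polynomials $p_\alpha$ are real.

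Let $\mathcal M$ be the variety of representations of the fundamental group in $\PGL_n(\CC)$, equipped at each puncture with an invariant filtration of the given type. The pairs consisting of a group element and an invariant filtration form a manifold of dimension $d$. So $\mathcal M$ is cut out by the surface relation in a manifold of dimension $d(2h+r)$. An element of $\mathfrak{sl}_n$ that is orthogonal to the image of the differential of this relation commutes with the holonomy and preserves the filtrations. At $D$ it vanishes, by Lemma \ref{lem:scalar}. Thus $\mathcal M$ is smooth there, of dimension $d(2h-1+r)$.

An oper together with a projective frame at a base point defines a point of $\mathcal M$. This gives a holomorphic map $f$ from an open subset of $\mathcal O\times\PGL_n(\CC)$ to $\mathcal M$. Since $\sigma^2=1$, we can choose a frame for $D$ in which $\sigma$ is complex conjugation. Its image is then a real point. Let $W$ be the preimage under $df$ of the tangent space to $\mathcal M(\RR)$. Counting dimensions,
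$$
\dim_\RR W\ge d+r(n-1)\ ,
$$
with equality exactly when $f$ is transverse to $\mathcal M(\RR)$.

For any nearby framed oper, conjugation in the frame extends to a flat antilinear involution on the universal cover. We scale it to have determinant one. On $f^{-1}(\mathcal M(\RR))$ it preserves the filtrations and has a multiplier, necessarily that of $\sigma$. Along a vector in $W$ the same holds to first order. The variation $\dot p$ is therefore real, and we obtain a linear map $W\to\RR^{r(n-1)}$.

Consider a vector in its kernel. Differentiating \eqref{eq:levelt} shows that $\dot G$ is tempered, so the variation of the oper vanishes by Lemma \ref{lem:orth}(ii). Then $\dot\sigma\sigma^{-1}$ is flat and traceless, and it vanishes by Lemma \ref{lem:scalar}. So the kernel consists of the real changes of frame, and has dimension $d$. It follows that $f$ is transverse to $\mathcal M(\RR)$, and that $p$ is a submersion on $f^{-1}(\mathcal M(\RR))$. A local section gives the family.
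\end{proof}

\subsection{Gluing}

\begin{lemma}\label{lem:approx}
For $L$ large there are opers $b_L$ on $X_L$, asymptotic to the data, and smooth antilinear involutions $\sigma_L$, defined up to roots of unity, such that in every $C^k$ norm
$$
\sigma_L=O(L^C)\ ,\qquad\nabla\sigma_L=O(e^{-cL})\ .
$$
On the core, $\sigma_L$ converges to the real structure of $D$.
\end{lemma}

\begin{proof}
At a node, let $\chi$ be the common value of the ratios in \eqref{eq:charge}. We have $\chi^n=1$, since $\det(\sigma_-\sigma_+^{-1})=1$. We look for $p$, with small real roots $s_j$, such that at every node
\begin{equation}\label{eq:match}
e^{2iLS}\sigma_+(p)=\chi\,\sigma_-(p)\ .
\end{equation}
On $E_\alpha$, the map $\sigma_-(p)\sigma_+(p)^{-1}$ commutes with $S$. So it equals $u_{\alpha,p}(S)$ for a polynomial $u_{\alpha,p}$ of degree less than $k_\alpha$, depending smoothly on $p$. Both involutions preserve the eigenline of a real root $s_j$ of $p_\alpha$, so $|u_{\alpha,p}(s_j)|=1$. Consider the equations
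$$
s_j=\frac{\pi e_j}{L}+\frac1{2iL}\log\frac{u_{\alpha,p}(s_j)}{u(\mu_\alpha)}\ ,
$$
for all nodes at once. The right hand sides are real, and they sum to zero at each node because the determinant is one. For $L$ large they define a contraction of a small ball. The fixed point satisfies $s_j=\pi e_j/L+O(L^{-2})$. As the points of a charge are distinct, each $p_\alpha$ has simple roots. So $S$ is diagonalizable, and \eqref{eq:match} follows.

Let $b_L$ be the point $D_p\in B$, viewed as an oper on $X_L$. Use the involutions of Lemma \ref{lem:family} on the core and on the half necks. They are $O(L^C)$, because $S$ has real spectrum. By \eqref{eq:end} and \eqref{eq:match}, near the middle of a neck they agree up to the factor $\chi$ and an error $O(e^{-cL})$. Interpolate between them there to get $\tilde\sigma$, and set $\sigma_L=\tilde\sigma(\tilde\sigma^2)^{-1/2}$. The bound on $\nabla\sigma_L$ follows from \S\ref{sec:plumbing}.
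\end{proof}

\begin{proposition}\label{prop:exist}
For $L$ large there is a real oper on $X_L$ within $O(e^{-cL})$ of $b_L$. These opers are asymptotic to the data.
\end{proposition}

\begin{proof}
We write $\lesssim$ for an inequality up to a factor $L^C$, and $\epsilon$ for any quantity of size $O(e^{-cL})$. Unmarked norms of sections are $L^2$ norms, and $H^k$ denotes the Sobolev spaces. All coefficients below are polynomially bounded in $L$, and hence so are the constants in the elliptic estimates.

Let $\gf$ be the bundle of traceless endomorphisms of $V$. Conjugation by $\sigma_L$ defines a real form $\gf_\RR$. It splits $\gf$-valued forms and $\PGL_n(\CC)$-connections into real and imaginary parts. The imaginary part of $\nabla$ is $\epsilon$. Let $d_0$ be the covariant derivative of its real part, whose curvature is also $\epsilon$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:poincare}
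\|\xi\|\lesssim\|d_0\xi\|\ ,\qquad\|\zeta\|\lesssim\|d_0^*\zeta\|\ ,
\end{equation}
for $\xi\in\Omega^0(\gf_\RR)$ and $\zeta\in\Omega^2(\gf_\RR)$.

The quotient of $\gf$ by the lower triangular matrices is an iterated extension of bundles $K^{-k}$ with $k\ge1$. On each of these, the Bochner formula for the hyperbolic metric gives $\|f\|\lesssim\|\dbar f\|$. So for any section $\xi$ of $\gf$, the entries above the diagonal are bounded in $H^{n+1}$ by $L^C\|\nabla\xi\|_{H^n}$. The $(j,j+1)$ entries of $\partial\xi-[A,\xi]$ then control the differences of the diagonal entries. As $\tr\xi=0$, the whole first row is controlled. The $j$-th row of $\partial\xi-[A,\xi]$ controls row $j+1$ of $\xi$ in terms of row $j$. Hence $\|\xi\|\lesssim\|\nabla\xi\|_{H^n}$.

For a unit eigensection of $\nabla^*\nabla$ with eigenvalue at most one, $\|\nabla\xi\|_{H^{2n}}\lesssim1$. Interpolation then gives $1\lesssim\|\nabla\xi\|^{1/2}$. This bounds the lowest eigenvalue from below and proves the first inequality. The second follows from it, since the Hodge star and the metric conjugate $d_0^*$ to the dual connection, and the trace form identifies $\gf_\RR$ with its dual.

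\emph{Step 2.} For $a\in B$, let $\psi=-\dot A\,dz$ be the variation of $\nabla$. Define
$$
\mathcal L(a,\xi,\zeta)=\im\psi-d_0\xi+d_0^*\zeta\ ,\qquad\mathcal L:B\oplus H^3\oplus H^3\longrightarrow H^2\ .
$$
Its index is $\dim_\RR B+(2-2g)(n^2-1)=0$. Put $\phi=\mathcal L(a,\xi,\zeta)$ and $\mathcal N=\|a\|+\|\xi\|+\|\zeta\|$.

The form $\im\psi-d_0\xi$ is $d_0$-closed up to $\epsilon\mathcal N$. Pairing $\phi$ with $d_0^*\zeta$ therefore gives
$$
\|d_0^*\zeta\|+\|\im\psi-d_0\xi\|\lesssim\|\phi\|+\epsilon\mathcal N\ .
$$
Next, $\int\tr(\psi\wedge d_0\xi)=\epsilon\mathcal N^2$ by Stokes' theorem. As in Lemma \ref{lem:orth}, $\int\tr(\psi\wedge\im\psi)$ is a fixed nonzero multiple of $\int|q^tG_L\eb_n|^2$, where $G_L$ is the matrix of $\sigma_L$. The last integral is at least $c\|a\|^2$, by \eqref{eq:nonzero} and convergence on the core. Hence $\|a\|\lesssim\|\phi\|+\epsilon\mathcal N$. With \eqref{eq:poincare} we conclude that $\mathcal N\lesssim\|\phi\|$. So $\mathcal L$ is invertible, and $\|\mathcal L^{-1}\|\lesssim1$.

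\emph{Step 3.} Let $\nabla'=e^{i\xi}(\nabla+\psi)e^{-i\xi}$. The map
$$
(a,\xi,\zeta)\longmapsto\im\nabla'+d_0^*\zeta
$$
has value $\epsilon$ and derivative $\mathcal L$ at the origin. Its second derivative is $\lesssim1$ on a ball of radius $L^{-C}$. By the contraction principle it has a zero of size $\epsilon$.

Let $d_1$ be the covariant derivative of $\re\nabla'$. Since $\nabla'$ is flat, $d_1\im\nabla'=0$, and so $d_1d_0^*\zeta=0$. Now $d_1-d_0$ is $\epsilon$ in $C^0$, so \eqref{eq:poincare} gives
$$
\|d_0^*\zeta\|^2=\langle(d_0-d_1)d_0^*\zeta,\zeta\rangle\le\epsilon\,\|d_0^*\zeta\|^2\ .
$$
Thus $\im\nabla'=0$, and the oper $b_L+a$ is real. Its exponents are exponentially close to those of $b_L$.
\end{proof}

\subsection{Conclusion of the proof}

Corollary \ref{cor:cover} and Proposition \ref{prop:converge} define the map in Theorem \ref{thm:main}. It is injective by Proposition \ref{prop:unique}.

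Given the data, let $D_L$ be the real opers of Proposition \ref{prop:exist}. We claim that they depend continuously on $L$ for $L$ large. Otherwise there are points of discontinuity $L_\ell\to\infty$. Then there are $L_\ell'$, as close to $L_\ell$ as we like, at which the sheet through $D_{L_\ell}$ differs from $D_{L'_\ell}$. This produces two sequences on $X_{L'_\ell}$ that are asymptotic to the data and never equal, contrary to Proposition \ref{prop:unique}. So the $D_L$ eventually lie on one sheet, and the map is surjective.

Finally, replace the plumbing at one node by $z_+z_-=e^{-L-it}$, for $0\le t\le2\pi$. By \eqref{eq:end} this multiplies $u(\mu_j)$ by $e^{-im_jt}$, so $\{(m_j,e_j-m_jt/2\pi)\}$ is a charge. The proofs of Propositions \ref{prop:unique} and \ref{prop:exist} are uniform in $t$. As above, for $L$ large the corresponding real opers lie on one sheet. The marked surfaces at $t=0$ and $t=2\pi$ differ by a Dehn twist, and Theorem \ref{thm:main} follows.

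For Corollary \ref{cor:pants}, choose logarithms of the phases $u(\mu)$. Charges then become $n$-element subsets of $\ZZ^2$ modulo translation, with prescribed first coordinates. On the other hand, $(\Lambda\times\Lambda)/S_n$ is the set of $n$-element multisets in $\ZZ^2$ modulo translation. Adding $0,1,2,\dots$ to the second coordinates in each column, in increasing order, is a bijection from multisets to subsets. When all components of $X^\circ$ are pairs of pants, this gives the stated formula.

For Corollary \ref{cor:graft}, let $D$ be the $(n-1)$-st symmetric power of the oper uniformizing $X^\circ$. It is real, and all of its exponents vanish. Its charges are given by $m=0$ and $e=\rho+\lambda$, with $\lambda$ dominant. By Corollary \ref{cor:cover}, the symmetric power of a real $\PGL_2$-oper remains one throughout Teichm\"uller space. Its charges are then arithmetic progressions, which forces $\lambda$ to be a multiple of $\rho$.

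\end{document}
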